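\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\m}{\mathfrak m}
\newcommand{\s}{\mathfrak s}
\newcommand{\HH}{\mathcal H}
\newcommand{\I}{\mathcal I}
\newcommand{\RR}{\mathcal R}
\newcommand{\MM}{\mathcal M}
\newcommand{\nb}{\nabla^{\partial}}
\newcommand{\eps}{\epsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}

\title{On gluing noncollapsed $RCD$ spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

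\begin{document}

\begin{abstract}
We prove the gluing conjecture of Kapovitch, Ketterer and Sturm: the space obtained by gluing two noncollapsed $RCD(K,n)$ spaces along an intrinsic isometry of their boundaries is $RCD(K,n)$ whenever it is complete. In particular, doubling always preserves the condition. For weighted spaces we give a necessary and sufficient condition in terms of mean curvature. We also obtain the Laplacian comparison for the distance from the boundary and the stability of boundary points.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and Statement of Main Results}

Lower curvature bounds in the sense of Alexandrov are preserved when a space is doubled (Perelman \cite{Per}) and, more generally, when two spaces are glued along an intrinsic isometry of their boundaries (Petrunin \cite{Pet}). Kapovitch, Ketterer and Sturm \cite{KKS} showed that gluing Alexandrov spaces also preserves synthetic lower Ricci bounds. They conjectured that the Alexandrov assumption can be dropped \cite[Conjecture 1.6]{KKS}. In this article we prove their conjecture.

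To state the result, let $n\ge2$. An $RCD(K,n)$ space $X$ is noncollapsed if its measure is $\HH^n$. Its boundary $\partial X$ is the closure of the set $\partial^*X$ of points at which the half-space $\R^n_+$ is a tangent cone \cite{DPG18}. The induced length metric $d_{\partial X}$ may take the value $\infty$. Glued spaces carry the quotient metric.

\begin{theorem}[Glued spaces]\label{main}
For $i=0,1$ let $X_i$ be a noncollapsed $RCD(K,n)$ space and let $Y_i$ be a nonempty, open and closed subset of $\partial X_i$. Let $\I:Y_0\to Y_1$ be an isometry of the induced length metrics. If $Z=X_0\cup_\I X_1$ is complete, then $(Z,d_Z,\HH^n)$ satisfies the condition $RCD(K,n)$.
\end{theorem}

\begin{remark}
Completeness is part of the $RCD$ condition, so this hypothesis is necessary. It is automatic for doubles and for compact $Y_0$, but it can fail already for hyperbolic surfaces (Example \ref{ex1}). We make no claim about the completion of an incomplete glued space.
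\end{remark}

\begin{corollary}[Doubled spaces]\label{double}
The double of a noncollapsed $RCD(K,n)$ space with nonempty boundary is a noncollapsed $RCD(K,n)$ space.
\end{corollary}

In the presence of weights we can say exactly when gluing preserves the curvature bound. Disintegrate $\m=\Phi\HH^n$ along the geodesics $\gamma$ that realize the distance from $\partial X$, with densities normalized by $h_\gamma(0)=1$. In the spirit of \cite{Ket20}, the \emph{mean curvature} $H(p)$ is the mean of $-h_\gamma'(0)$ over the geodesics starting at $p$. We will see in Section \ref{sec:reilly} that it is defined $\HH^{n-1}$-a.e.\ on $\partial X$.

\begin{theorem}[Weighted glued spaces]\label{weighted}
Let $X_0,X_1$ be noncollapsed $RCD(K',n)$ spaces for some $K'\in\R$, and let $Y_i$ and $\I$ be as above. Let $\Phi_i:X_i\to(0,\infty)$ be locally Lipschitz with $\Phi_0=\Phi_1\circ\I$ on $Y_0$, and suppose that $X_i$ with the measure $\m_i=\Phi_i\HH^n$ is $RCD(K,N)$, $N<\infty$. Then $(Z,d_Z,\m_0+\m_1)$ is $RCD(K,N)$ if and only if $Z$ is complete and
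\begin{equation}\label{H}
H_0+H_1\circ\I\ge0\qquad\HH^{n-1}\text{-a.e.\ on }Y_0.
\end{equation}
\end{theorem}

The proofs depend on the following properties of the boundary.

\begin{theorem}\label{boundary}
Let $X$ be a noncollapsed $RCD(K,n)$ space with $\partial X\neq\emptyset$, and let $\rho=d(\cdot,\partial X)$.
\begin{enumerate}[(i)]
\item $\Delta\rho\le-K\rho$ weakly on $X\setminus\partial X$.
\item Under noncollapsed convergence of such spaces, limits of boundary points are boundary points. If $p\in\partial X$ and $\HH^n(B_1(p))\ge v$, then $\HH^{n-1}(\partial X\cap B_r(p))\ge c(n,K,v)\,r^{n-1}$ for $r\le1$.
\item The metrics $d_{\partial X}$ and $d$ are locally bi-Lipschitz equivalent on $\partial X$.
\end{enumerate}
\end{theorem}

Part (i) answers Open Question 7.3 of Bru\`e, Naber and Semola \cite{BNS}. Part (ii) settles the stability of boundary points, which was left open there. It also implies that $\partial X$ coincides with the boundary defined by Kapovitch and Mondino \cite{KM}.

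\begin{remark}
By (i), $H\ge-\partial_\nu\log\Phi$, where $\nu$ is the inner normal. Hence Theorem \ref{main} is a special case of Theorem \ref{weighted}. Moreover, \eqref{H} is weaker than the hypothesis $\partial_\nu\Phi_0+\partial_\nu\Phi_1\le0$ of \cite[Theorem 1.1]{KKS}, so we recover that theorem for positive weights. Positivity cannot simply be omitted (Example \ref{ex2}).
\end{remark}

\begin{remark}
Apart from \cite{KKS}, the closest earlier results are the following. Doubles of smooth convex domains were treated by Profeta and Sturm \cite{PS}. Ketterer found the sharp gluing criterion for smooth weighted manifolds, whose boundaries need not be convex \cite{Ket23}. Parts (i) and (ii) of Theorem \ref{boundary} were proved in \cite{BNS} for noncollapsed limits of manifolds with convex boundary, and Corollary \ref{double} for such limits appears in \cite{Ket24}. Pasqualetto, Peng and Violo \cite{PPV} recently established equivalences between several necessary conditions for Corollary \ref{double}.
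\end{remark}

Let us describe the proof. The argument of \cite{KKS} starts from Petrunin's theorem, which provides \emph{some} curvature bound on $Z$. Nothing of this kind is available here, and we verify Bochner's inequality on $Z$ directly. There are two difficulties.

The first is to pass from convexity of the boundary, which is encoded in Bochner's inequality for Neumann functions, to mean convexity. Near $\partial^*X$ we take the trace in a frame given by harmonic functions. The frame may degenerate at small scales, but after integration over all scales the errors are absorbed by the Hessian term in Bochner's inequality. The rest of $\partial X$ is removed with the help of the refined Kato inequality. See \cite{GV} for this inequality on $RCD$ spaces, and \cite{HS,AS} for removability results on almost smooth spaces.

The second difficulty is that nothing is known about the regularity of solutions across the glued set. We therefore replace the transmission condition by a Robin coupling with a large parameter. This reduces the problem to a version of Reilly's formula \cite{Rei} on each piece, in which only first derivatives along the boundary occur. The sign we exploit is the one familiar from the Robin problem on convex domains \cite{Gri}.

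\subsection{Application to the Dirichlet heat flow}
Let $P_t$ be the heat semigroup of $X$ and $P^0_t$ the Dirichlet heat semigroup of $X\setminus\partial X$. As in \cite{KKS}, Corollary \ref{double} and \cite[Theorem 1.26]{PS} give the following.

\begin{corollary}
On every noncollapsed $RCD(K,n)$ space, $|\nabla P^0_tf|\le e^{-Kt}P_t|\nabla f|$ a.e.\ for all $f\in W^{1,2}_0(X\setminus\partial X)$.
\end{corollary}

\subsubsection*{Plan of the article}
Section 2 collects known results. In Section 3 we prove parts (i) and (ii) of Theorem \ref{boundary}, and in Section 4 the Reilly inequality. Section 5 treats gluing along bi-Lipschitz maps. In Section 6 we prove part (iii) and deduce Theorems \ref{main} and \ref{weighted}.

\section{Preliminaries}

\subsection{Calculus on $RCD$ spaces}
We use the second order calculus of \cite{Gig}. The Laplacian $\Delta$ is the one of the Cheeger energy. Thus an equation on an open set that meets the boundary includes the Neumann condition. For $f\in D(\Delta)$ we have $|\nabla|\nabla f||\le|\Hess f|\in L^2$. Set
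\begin{multline*}
\RR(f,\phi)=\int\Big[\phi\big(|\Hess f|^2+K|\nabla f|^2-(\Delta f)^2\big)\\
+\Hess f(\nabla f,\nabla\phi)-\Delta f\ip{\nabla f}{\nabla\phi}\Big]d\m .
\end{multline*}
Bochner's inequality states that $\RR(f,\phi)\le0$ for bounded Lipschitz $\phi\ge0$. It can be localized, and if $\Delta f\in W^{1,2}_{loc}$ it reads
\begin{equation}\label{bochner}
\tfrac12\Delta|\nabla f|^2\ge|\Hess f|^2+\ip{\nabla f}{\nabla\Delta f}+K|\nabla f|^2 .
\end{equation}
On a noncollapsed space the tangent module has dimension $n$ and $\operatorname{tr}\Hess f=\Delta f$ \cite{Han,DPG18}.

We also use the following standard tools: cutoff functions with $r|\nabla\chi|+r^2|\Delta\chi|\le C$ at scale $r$ \cite{MN}; Gaussian bounds for the heat kernel and its gradient \cite{JLZ}; the estimate $\sup_{B_r}|\nabla f|\le C\sup_{B_{2r}}(|f|/r+r|\Delta f|)$ for $r\le1$ \cite{Jiang}; and the local strong $W^{1,2}$-compactness, along converging spaces, of functions that are bounded in $L^2$ together with their Laplacians \cite{AH}.

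\begin{theorem}[\cite{AGS,EKS,AMS,CMi,Li}]\label{BE}
Let $(Z,d,\m)$ be complete and infinitesimally Hilbertian, with $\int e^{-Cd(o,\cdot)^2}d\m<\infty$ for some $C$ and $o$. Suppose that Sobolev functions with $|\nabla f|\le1$ have $1$-Lipschitz representatives, and that
\[
\frac12\int|\nabla f|^2\Delta\phi\,d\m\ge\int\phi\Big(\frac{(\Delta f)^2}N+\ip{\nabla f}{\nabla\Delta f}+K|\nabla f|^2\Big)d\m
\]
for all $f,\phi\in D(\Delta)$ with $\Delta f\in W^{1,2}$, $\phi\ge0$ and $\phi,\Delta\phi\in L^\infty$. Then $Z$ is $RCD(K,N)$. The converse also holds.
\end{theorem}

By a \emph{test function} we mean a compactly supported Lipschitz function with bounded Laplacian. We say that $\Delta F\ge cF$ holds \emph{very weakly} in an open set $U$ if $\int F(\Delta\phi-c\phi)\ge0$ for all test functions $\phi\ge0$ supported in $U$. This is a local property.

\begin{lemma}\label{veryweak}
If $0\le F\in L^1_{loc}(U)$ and $\Delta F\ge cF$ very weakly, then $F$ is locally bounded.
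\end{lemma}

\begin{proof}
Let $\chi$ be a cutoff function equal to $1$ on a ball $2B$, and let $\psi\ge0$ be bounded and supported in $B$. Take $\phi=\chi\int_0^1e^{-ct}P_t\psi\,dt$. The heat kernel bounds give $\Delta\phi-c\phi\le-\psi+C\|\psi\|_{L^1}1_{\supp\chi}$. Hence $\int F\psi\le C'\|\psi\|_{L^1}$.
\end{proof}

\subsection{The boundary}
For a noncollapsed space $X$ we write $\Omega=X\setminus\partial X$ and $\sigma=\HH^{n-1}|_{\partial X}$. The density $\theta(x)=\lim_{r\to0}\HH^n(B_r(x))/(\omega_nr^n)$ is lower semicontinuous, and $\theta\le\frac12$ on $\partial X$. Volume is continuous under Gromov--Hausdorff convergence, and volume cones are metric cones \cite{DPG16,DPG18}. The vertices of a cone form a Euclidean factor.

\begin{theorem}[Bru\`e--Naber--Semola \cite{BNS}]\label{bns}
Let $X$ be a noncollapsed $RCD(K,n)$ space.
\begin{enumerate}[(a)]
\item $\partial X$ is $(n-1)$-rectifiable, $\supp\sigma=\partial X$ and $\sigma(\partial X\setminus\partial^*X)=0$.
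\item If $\HH^n(B_1(x))\ge v$ and $s\le r\le1$, then $\sigma(B_r(x))\le Cr^{n-1}$ and $\HH^n(B_r(x)\cap\{\rho<s\})\le Csr^{n-1}$, where $C=C(n,K,v)$.
\item The measures $\sigma$ converge weakly under noncollapsed convergence.
\item If $p_j\in\partial X$, $p_j\to p_0\in\partial^*X$ and $r_j\to0$, then $(X,d/r_j,p_j)\to(\R^n_+,0)$ and $\rho/r_j\to x_n$.
\item Given $p_0\in\partial^*X$ and $\eps>0$, there is a harmonic map $u=(u_1,\dots,u_{n-1})$ near $p_0$ whose Gram matrix $G_{ij}=\ip{\nabla u_i}{\nabla u_j}$ has the following property. For all $p\in\partial X$ near $p_0$ and all small $r$ there is a matrix $T$ with $\fint_{B_r(p)}|TGT^t-I|\le\eps$.
\end{enumerate}
\end{theorem}

Parts (a)--(c) are the structure and boundary volume convergence theorems of \cite{BNS}, and (d) follows from their volume $\eps$-regularity theorem. Part (e) is their version \cite[Section 3]{BNS} of the transformation theorem of \cite{CJN}, which applies because of (d).

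\subsection{Averages and traces}\label{sec:traces}
Let $\zeta_r(x,y)=(1-d(x,y)/r)^+$, and let $F_r(x)$ be the mean of $F$ with respect to $\zeta_r(x,\cdot)\HH^n$. For every constant $c$,
\begin{equation}\label{moll}
r|\nabla F_r|(x)+r|\partial_rF_r|(x)\le C\fint_{B_r(x)}|F-c| .
\end{equation}
By \cite{Deng}, $RCD(K,N)$ spaces are non-branching, and almost every pair of points is joined by a geodesic consisting of regular points. Such geodesics lie in $\Omega$, so $\Omega$ is connected. Let $F\in W^{1,2}_{loc}(\Omega)$ with $F,|\nabla F|\in L^1_{loc}(X)$. The segment inequality then shows that $F$ satisfies the $L^1$-Poincar\'e inequality on all balls of $X$. If $F,|\nabla F|\in L^2_{loc}(X)$, then \eqref{moll} gives $F\in W^{1,2}_{loc}(X)$.

Let $\mu$ be a compactly supported measure with $\mu(B_r)\le Cr^{n-1}$ for all balls, and let $p>1$. Summing the Poincar\'e inequality over dyadic scales yields
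\begin{equation}\label{trace}
\Big\|\sup_{r<t}|F_r-F_t|\Big\|_{L^p(\mu)}\le Ct^{1-1/p}\|\nabla F\|_{L^p},\qquad t\le1,
\end{equation}
where the last norm is taken over the $Ct$-neighborhood of $\supp\mu$. So the trace $\lim_{r\to0}F_r$ exists, and it defines a compact operator $W^{1,2}\to L^2(\mu)$. Suppose that $\mu_j\to\mu$ weakly with uniform constants, and that $F_j\to F$ in $L^1$ with gradients bounded in $L^p$. Then \eqref{trace} shows that $F_j\mu_j\to F\mu$ weakly. The same holds along blow-up sequences.

The set $\partial X$ is rectifiable with Euclidean tangents. A function which is Lipschitz on each of countably many sets covering almost all of $\partial X$ therefore has an approximate gradient $\nb$. For compact $L\subset\partial X$ let $\MM(L)$ be the Haj\l asz space \cite{Haj} of all $q\in L^2(\sigma)$ that vanish outside $L$ and satisfy
\[
|q(x)-q(y)|\le d(x,y)(a(x)+a(y))
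\]
a.e.\ on a compact neighborhood of $L$ for some $a\in L^2(\sigma)$. It is a Banach space with norm $\|q\|_2+\inf\|a\|_2$, and $\|\nb q\|_2\le C\|q\|_{\MM(L)}$. Put $\MM=\bigcup_L\MM(L)$.

Every $q\in\MM$ is a limit, in the norm $\|q\|_2+\|\nb q\|_2$, of test functions with uniformly bounded supports. Indeed, by Lipschitz truncation we may assume that $q$ is Lipschitz on $X$. Then the functions $\chi P_tq$ converge uniformly with bounded Lipschitz constants, so their tangential gradients converge weakly, and Mazur's lemma applies.

\subsection{$1D$ localisation}\label{sec:needles}
Let $(X,d,\m)$ be $RCD(K,N)$ and let $\rho$ be the distance from a closed null set. By \cite{CM} there is an essentially unique disintegration
\[
\m=\int\gamma_\#(h_\gamma\,ds)\,d\mathfrak q(\gamma)
\]
along \emph{needles}, that is, maximal geodesics $\gamma:(0,L_\gamma)\to X$ with $\rho(\gamma(s))=s$. Each $h_\gamma$ is a $CD(K,N)$ density. In particular $\log h_\gamma$ is semiconcave and $h_\gamma$ has a finite limit at $0$. The absolutely continuous part of $\Delta\rho$ is $(\log h_\gamma)'$. There is an analogous disintegration for signed distance functions.

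Apply the second order differentiation formula of \cite{GT} to translations along needles. It shows that for $v\in D(\Delta)$ and $\mathfrak q$-a.e.\ $\gamma$ the function $(v\circ\gamma)'$ is locally absolutely continuous, and
\begin{equation}\label{second}
(v\circ\gamma)'=\ip{\nabla v}{\nabla\rho},\qquad(v\circ\gamma)''=\Hess v(\nabla\rho,\nabla\rho).
\end{equation}

\section{The distance from the boundary}

In this section $X$ is a noncollapsed $RCD(K,n)$ space with boundary, and integrals are taken with respect to $\HH^n$. Fix $\lambda>|K|$ and a nonzero $1$-Lipschitz function $g\ge0$ with compact support in $\Omega$. Let $f\in W^{1,2}_0(\Omega)$ solve
\[
\lambda f-\Delta f=g\quad\text{in }\Omega,\qquad\text{and put }w=|\nabla f| .
\]
The function $f$ is bounded, positive in $\Omega$ and subharmonic on $X\setminus\supp g$. Our goal is the estimate $w\le1/(K+\lambda)$.

\subsection{Regular boundary points}

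\begin{proposition}\label{regular}
Every $p_0\in\partial^*X$ has a neighborhood in $X$ on which $w\in W^{1,2}\cap L^\infty$, $\Hess f\in L^2$ and, weakly,
\begin{equation}\label{dirbochner}
\tfrac12\Delta w^2\ge|\Hess f|^2+(K+\lambda)w^2 .
\end{equation}
\end{proposition}

We will choose $\beta=\beta(n)\le\frac14$ and then $\eps=\eps(n)\ll\beta$. In this subsection $C$ and $c$ depend only on $n$, and not on $\beta$ or $\eps$. Constants $C_*$ may depend on all data except the parameters $r,s,t_0$.

By Theorem \ref{bns}(c),(d), $\sigma$ is Ahlfors regular near $p_0$. Hence $f$ satisfies the scale invariant H\"older decay estimate at nearby boundary points \cite{BMS}. Part (d) also provides Harnack chains. The usual iteration \cite{CFMS} now gives the Carleson estimate $\sup_{B_r(p)}f\le Cf(x)$ for $p\in\partial X$ near $p_0$, small $r$, and $x\in B_r(p)$ with $\rho(x)\ge r/2$. Consequently, along any sequence as in (d), suitable multiples of $f$ subconverge to a positive harmonic function on the open half-space that vanishes on its boundary, that is, to a multiple of $x_n$. The convergence is locally uniform, and the lengths of the gradients converge in $L^1_{loc}$.

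Together with Theorem \ref{bns}(e) this gives a harmonic map $u$ and a ball $U=B_{r_0}(p_0)$, with $\lambda r_0^2\le\eps$ and far from $\supp g$, such that the following holds. If $x\in U$, $\rho(x)/4\le r\le r_0$ and $B=B_{100r}(x)$, then
\begin{equation}\label{flat}
\fint_B\big|G_r(x)^{-\frac12}GG_r(x)^{-\frac12}-I\big|
+\fint_B\Big|\frac w{w_r(x)}-1\Big|
+\frac1r\sup_B\Big|\frac f{w_r(x)}-\rho\Big|\le\eps .
\end{equation}
All estimates below refer to compact subsets of $U$. Put
\[
A_r=G_r^{-1},\qquad\bar A(x)=A_{\rho(x)}(x),\qquad\bar w(x)=w_{\rho(x)}(x).
\]
For a family $\xi=(\xi_1,\dots,\xi_{n-1})$ of numbers, vectors or tensors we write $|\xi|_A^2=A^{ij}\ip{\xi_i}{\xi_j}$, summing over repeated indices. By \eqref{flat} and the gradient estimate,
\begin{equation}\label{sup}
w\le C\bar w,\qquad|\nabla u|_{\bar A}\le C,\qquad\tfrac12\rho\bar w\le f\le2\rho\bar w .
\end{equation}
By \eqref{moll} and \eqref{flat}, the logarithmic derivatives of $w_r(x)$ and of the quadratic form $A_r(x)$ with respect to $x$ and $r$ are at most $C\eps/r$. Hence, for $y\in B_{10r}(x)\cap\Omega$,
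\begin{equation}\label{slow}
\bar w(y),\bar A(y)\ \text{ agree with }\ w_r(x),A_r(x)\ \text{ up to a factor }\ C(r/\rho(y))^{C\eps}.
\end{equation}
In particular $\bar w^{\pm1}$ and $\bar A^{\pm1}$ are bounded by $C_*\rho^{-C\eps}$.

We will need Hardy's inequality
\begin{equation}\label{hardy}
\int\frac{\xi^2}{\rho^2}\le C\int|\nabla\xi|^2\qquad\text{for $\xi\in W^{1,2}$ compactly supported in }U\cap\Omega .
\end{equation}
To prove it, test $\Delta f=\lambda f$ with $\xi^2/f$ to get $\int\xi^2w^2/f^2\le4\int|\nabla\xi|^2+2\lambda\int\xi^2$. By \eqref{flat} we have $w/f\ge c/\rho$ on half of each ball $B_{\rho(x)/10}(x)$. The Poincar\'e inequality on these balls and $\lambda\rho^2\le\eps$ give \eqref{hardy}.

Finally, let $v$ be locally Lipschitz with $\Delta v\in W^{1,2}_{loc}$. Since $\Delta u_i=0$,
\begin{equation}\label{bracket}
\dv\big(\nabla\ip{\nabla v}{\nabla u_i}-2\Hess u_i\,\nabla v\big)=\dv[\nabla u_i,\nabla v]=\ip{\nabla u_i}{\nabla\Delta v}
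\end{equation}
weakly. We first show that the tangential derivatives $z_i=\ip{\nabla f}{\nabla u_i}$ vanish at the boundary in a quantitative sense.

\begin{lemma}\label{decay}
For $U'\Subset U$ and small $r$ we have $\int_{U'\cap\{r<\rho<2r\}}|z|^2/\rho^2\le C_*r^{-C\eps}$.
\end{lemma}

\begin{proof}
We replace the Dirichlet condition by a potential that is almost invariant under $\nabla u$.

{\bf 1.} Let $\Theta_s(x)=c_ns^{-n}\int\zeta_s(x,y)\,dy$, normalized to be $1$ on $\R^n$. Since $u_i$ is harmonic, $\int_{B_s(x)}\ip{\nabla u_i}{\nabla d_x}=0$. Therefore
\[
\ip{\nabla u_i}{\nabla\Theta_s}(x)=-\frac{c_n}{s^{n+1}}\int_{B_s(x)}\Big(\ip{\nabla u_i}{\nabla d_y}(x)+\ip{\nabla u_i}{\nabla d_x}(y)\Big)dy .
\]
By \eqref{second} for $d_x$ and $d_y$, for a.e.\ $(x,y)$ the integrand is bounded by the integral of $|\Hess u_i|$ over the geodesic from $x$ to $y$. The segment inequality gives $\|\ip{\nabla u}{\nabla\Theta_s}\|_{L^2}\le C_*$.

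Let $V=s^{-2}\min\{1,(9-10\Theta_s)^+\}$. If $r_0$ was chosen small enough, Theorem \ref{bns}(d) and volume comparison give
\[
V=s^{-2}\text{ on }\{\rho\le cs\},\qquad V=0\text{ on }\{\rho\ge s\},\qquad\|\ip{\nabla u}{\nabla V}\|_{L^2}\le C_*s^{-2}.
\]

{\bf 2.} Let $v\in f+W^{1,2}_0(U)$ solve $\Delta v=(\lambda+V)v$ in $U$. Fix $\delta=C\eps$ such that $C_*^{-1}\rho^{1+\delta}\le f\le C_*\rho^{1-\delta}$ and $w\le C_*\rho^{-\delta}$, and put $\tau=s^{1+2\delta}$. Let $\Lambda$ be a convex function that is constant on $[0,\tau]$, equals the identity on $[2\tau,\infty)$, and has $\Lambda''\le C/\tau$.

For small $s$ we have $s^2\le\rho\le cs$ on $\{\tau\le f\le2\tau\}$, and there $\Lambda''(f)w^2\le C_*s^{-1-6\delta}$. So $\Lambda(f)+M$ is a supersolution for a suitable $M=C_*s^{1-6\delta}$. Since $V=0$ on $\{f>M\}$, the function $(f-M)^+$ is a subsolution. Thus $|v-f|\le C_*s^{1-C\eps}$, and the gradient estimate gives
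\begin{equation}\label{vf}
|\nabla v|\le C_*s^{-C\eps},\qquad|\nabla(v-f)|\le C_*s^{1-C\eps}/\rho\quad\text{on }\{\rho>2s\}.
\end{equation}

{\bf 3.} Let $\tilde z_i=\ip{\nabla v}{\nabla u_i}$. The right side of \eqref{bracket} equals $(\lambda+V)\tilde z_i+v\ip{\nabla u_i}{\nabla V}$. The last term is supported in $\{\rho\le s\}$ and has $L^2$ norm at most $C_*s^{-1-C\eps}$. The Poincar\'e inequality on boundary balls of radius comparable to $s$ gives
\[
s^{-2}\int_{\{\rho<2s\}}\xi^2\le C\int(|\nabla\xi|^2+V\xi^2).
\]
Hence, testing \eqref{bracket} with $\chi^2\tilde z_i$ for a fixed cutoff function $\chi$, we obtain
\[
\int|\nabla(\chi\tilde z)|^2+s^{-2}\int_{\{\rho<2s\}}|\chi\tilde z|^2\le C_*s^{-C\eps}.
\]
We cut off between $\rho=s$ and $\rho=2s$ and apply \eqref{hardy}. This gives $\int_{\{\rho>2s\}}|\chi\tilde z|^2/\rho^2\le C_*s^{-C\eps}$. Now take $s=r^2$ and use \eqref{vf}.
\end{proof}

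Fix a Lipschitz function $\psi$ with compact support in $U$. For $t_0\in(0,1)$ put $\omega(t)=\min\{1,(t/t_0)^\beta\}$, and let
\[
e=\bar w^2|\Hess u|_{\bar A}^2,\qquad e'=e+|\Hess f|^2+\rho^{-2}|z|^2_{\bar A}.
\]
Since $\Hess u\in L^2$ and $\eps\ll\beta$, the function $\rho^\beta e$ is locally integrable in $U$.

\begin{lemma}\label{energy}
$\int\psi^2\omega(\rho)e'\le C\int\psi^2\omega(\rho)e+C_*$. In particular $\rho^\beta e'\in L^1_{loc}(U)$.
\end{lemma}

\begin{proof}
Let $\xi=\psi\,\omega(\rho)^{1/2}\min\{1,(\rho/r-1)^+\}$. Test \eqref{bracket} for $v=f$ with $\xi^2\bar A^{ij}z_j$. The term $\lambda z_i$ has the favorable sign, so
\[
\int\xi^2|\nabla z|^2_{\bar A}\le C\int\xi^2e+C\int\Big(|\nabla\xi|^2+\eps^2\frac{\xi^2}{\rho^2}\Big)|z|^2_{\bar A}.
\]
By \eqref{hardy}, applied to $\xi|z|_{\bar A}$, the same bound holds for $\int\xi^2\rho^{-2}|z|^2_{\bar A}$.

We consider the three parts of $\nabla\xi$. The derivative of $\omega$ contributes at most $C\beta^2\xi^2/\rho^2$ to $|\nabla\xi|^2$. For small $\beta$ this is absorbed, together with the term containing $\eps^2$. The derivative of $\psi$ contributes $C_*\int w^2$ to the integral. By Lemma \ref{decay}, the last factor contributes at most $C_*(r/t_0)^\beta r^{-C\eps}$, which tends to $0$ with $r$. Hence
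\begin{equation}\label{zest}
\int\psi^2\omega(\rho)\big(|\nabla z|_{\bar A}^2+\rho^{-2}|z|^2_{\bar A}\big)\le C\int\psi^2\omega(\rho)e+C_* .
\end{equation}

It remains to estimate $\Hess f$. Let $B=B_{\rho(x)/100}(x)$, let $G_B$ be the mean of $G$ over $2B$, and put $E=G_B^{-1/2}GG_B^{-1/2}-I$. By \eqref{flat}, $G_B^{-1}$ is comparable to $\bar A$ on $4B$. In dimension $n$, a symmetric endomorphism is controlled by its trace and its values on $n-1$ uniformly independent vectors. Since $\Hess f\,\nabla u_i=\nabla z_i-\Hess u_i\nabla f$, distinguishing the cases $|E|\le\frac12$ and $|E|>\frac12$ gives
\[
|\Hess f|^2\le C\big(|\nabla z|^2_{\bar A}+e+\lambda^2f^2\big)+C|E|^2|\Hess f|^2\quad\text{on }B.
\]
Inequality \eqref{bochner} in $\Omega$ implies $\int\xi^2|\Hess f|^2\le4\int w^2|\nabla\xi|^2$ for $\xi\in W_0^{1,2}(2B)$. We take for $\xi$ the product of $|E|$ and a cutoff function. The Poincar\'e inequality then gives $\int_B|E|^2|\Hess f|^2\le C\int_{4B}e$.

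Now sum over a Whitney covering and use \eqref{zest}. Since $\psi(y)^2\le2\psi(y')^2+C_*\rho^2$ for $y,y'\in4B$, the variation of $\psi$ only costs an additive constant $C_*$.
\end{proof}

Let $\eta:\R\to[0,1]$ be smooth, with $\eta=1$ on $(-\infty,\frac32]$ and $\eta=0$ on $[\frac52,\infty)$. Put $\eta_r=\eta(f/(rw_r))$ on $\{\rho<4r\}$ and $\eta_r=0$ elsewhere. By \eqref{flat}, $\eta_r=1$ on $\{\rho\le r\}$ and $\eta_r=0$ on $\{\rho\ge3r\}$. We have to control the flux
\[
D(r)=\int\psi^2\ip{\nabla\eta_r}{\nabla w^2}.
\]

\begin{lemma}\label{flux}
For small $r$,
\[
D(r)\le-c\int_{\{\rho<r\}}\psi^2\Big(\frac\rho r\Big)^{C\eps}e+C\int_{\{\rho<20r\}}\psi^2\Big(\frac\rho r\Big)^{\frac12}e'+C_*r^{\frac12}.
\]
\end{lemma}

\begin{proof}
Call a quantity \emph{negligible} if its absolute value is bounded by the last two terms, and write $\approx$ for equality up to such quantities. Let $S=\{r\le\rho\le3r\}$.

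{\bf 1.} Put $b(x)^2=\fint_{B_{10r}(x)}(\rho/r)^{1/2}e'$. By Theorem \ref{bns}(b), the means of $(r/\rho)^{3/4}$ over such balls are bounded by $C$. So Fubini's theorem shows that
\begin{equation}\label{negl}
\int_{\{\rho<3r\}}\psi^2b^2(r/\rho)^{3/4}\approx0 .
\end{equation}
Here the variation of $\psi$ costs $C_*r^{3/2}$, by Lemma \ref{energy}. The integral of $C_*w_r^2$ over $\{\rho<3r\}\cap\supp\psi$ is negligible as well.

For $\rho(x)\le3r$, \eqref{slow} and the Cauchy--Schwarz inequality give
\[
\fint_{B_{10r}(x)}\big(w_r(x)|\Hess u|_{A_r(x)}+|\Hess f|\big)\le Cb(x).
\]
By \eqref{moll} and the $L^1$-Poincar\'e inequality it follows that
\begin{equation}\label{coeff}
|\nabla w_r|+w_r\big|A_r^{-\frac12}(\nabla A_r)A_r^{-\frac12}\big|\le Cb .
\end{equation}

Let $I+E$ be the Gram matrix of the $n$ vectors $A_r^{1/2}\nabla u$, $\nabla f/w_r$. We claim that
\begin{equation}\label{gram}
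r^{-2}\int_S\psi^2w_r^2|E|^2\approx0 .
\end{equation}
The mixed entries of $E$ are $A_r^{1/2}z/w_r$, and they are controlled by $e'$. For the other entries let $x\in S$. By the $L^1$-Poincar\'e inequality, the means of $G$ and $w$ over $B_{r/10}(x)$ agree with $G_r$ and $w_r$ on that ball up to a relative error $Crb(x)/w_r(x)$. The $L^2$-Poincar\'e inequality on that ball and \eqref{sup} then give \eqref{gram}.

{\bf 2.} Put $M=w_r^2A_r$ and $\vartheta=\eta'(f/(rw_r))/(rw_r)$. The function $\vartheta$ is supported in $S$, and by \eqref{coeff}
\begin{equation}\label{theta}
|\nabla\eta_r-\vartheta\nabla f|\le\frac{Cb}{w_r},\qquad
\Big|\nabla\vartheta-\frac{\eta''(f/(rw_r))}{(rw_r)^2}\nabla f\Big|\le\frac{Cb}{rw_r^2}.
\end{equation}
We compute $\operatorname{tr}\Hess f=\lambda f$ in the above frame. Since
\[
A_r^{ij}\Hess f(\nabla u_i,\nabla u_j)=A_r^{ij}\big(\ip{\nabla u_i}{\nabla z_j}-\tfrac12\ip{\nabla f}{\nabla G_{ij}}\big),
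\]
we find
\[
\ip{\nabla f}{\nabla w^2}=M^{ij}\ip{\nabla f}{\nabla G_{ij}}-2M^{ij}\ip{\nabla u_i}{\nabla z_j}+2\lambda w_r^2f+O(w_r^2|E||\Hess f|).
\]
Multiply by $\psi^2\vartheta$ and integrate. The last two terms are negligible by Step 1. As $u_i$ is harmonic, the second term gives $2\int z_j\ip{\nabla u_i}{\nabla(\psi^2\vartheta M^{ij})}$. By \eqref{coeff} and \eqref{theta} this integrand is bounded by
\[
C\psi^2\big(r^{-2}|z|^2_{A_r}+b^2\big)+C_*w_r^2 ,
\]
so the second term is negligible too. Using \eqref{theta} again, we arrive at
\[
D(r)\approx\int\psi^2M^{ij}\ip{\nabla\eta_r}{\nabla G_{ij}}.
\]

{\bf 3.} The last integral equals
\[
\int\ip{\nabla(\psi^2\eta_rM^{ij})}{\nabla G_{ij}}-\int\eta_r\ip{\nabla(\psi^2M^{ij})}{\nabla G_{ij}}.
\]
The second integrand is at most $(C\psi^2b+C_*|\psi|w_r)(r/\rho)^{C\eps}e^{1/2}$. By Young's inequality and \eqref{negl}, its integral is negligible.

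For the first integral we apply \eqref{bochner} to the linear combinations of the $u_i$. These are harmonic in $U$, \emph{across} the boundary. Hence the matrix valued measure $\frac12\Delta G_{ij}-\ip{\Hess u_i}{\Hess u_j}-KG_{ij}$ is nonnegative definite on $U$. The first integral is therefore at most
\[
-2\int\psi^2\eta_rw_r^2|\Hess u|^2_{A_r}+C_*r^{1/2},
\]
and \eqref{slow} finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{regular}]
Suppose that $D\ge D_0>0$ on some interval $(0,r_1)$. We integrate Lemma \ref{flux} over this interval against $\omega(r)\,dr/r$. Since $\omega$ is nondecreasing and $\beta\le\frac14$,
\[
\int_\rho^{r_1}\Big(\frac\rho r\Big)^{C\eps}\omega(r)\frac{dr}r\ge\omega(\rho)\frac{1-(\rho/r_1)^{C\eps}}{C\eps},\qquad
\int_{\rho/20}^\infty\Big(\frac\rho r\Big)^{\frac12}\omega(r)\frac{dr}r\le C\omega(\rho),
\]
the first for $\rho<r_1$. With Lemma \ref{energy} we obtain
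\[
D_0\int_0^{r_1}\omega(r)\frac{dr}r\le\int\psi^2\omega(\rho)\,e\,\Big[C-\frac c\eps\big(1-(\rho/r_1)^{C\eps}\big)^+\Big]+C_* .
\]
If $\eps=\eps(n)$ is small, the bracket is negative near $\partial X$. Away from $\partial X$ the function $e$ is integrable. So the right side is bounded independently of $t_0$, whereas the left side tends to $\infty$ as $t_0\to0$. This contradiction shows that $\liminf_{r\to0}D(r)\le0$.

Now test \eqref{bochner} in $\Omega$ with $\psi^2(1-\eta_r)$. By Lemma \ref{energy} we have $|\nabla w^2|\in L^1_{loc}(U)$, so in the limit
\[
\int\psi^2\big(|\Hess f|^2+(K+\lambda)w^2\big)\le-\frac12\int\ip{\nabla\psi^2}{\nabla w^2}.
\]
Thus $\Hess f\in L^2_{loc}(U)$ and $w\in W^{1,2}_{loc}(U)$. For a general Lipschitz $\phi\ge0$ with compact support we take $\psi=\chi\sqrt{\phi+\delta}$ and let $\delta\to0$. This proves \eqref{dirbochner}, and $w$ is locally bounded by Lemma \ref{veryweak}.
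\end{proof}

\subsection{Singular boundary points}
In this subsection we assume that
\begin{equation}\label{visible}
\liminf_{r\to0}r^{1-n}\sigma(B_r(x))>0\qquad\text{for every }x\in\partial X .
\end{equation}
This assumption will be removed afterwards. Put $W=(w^2+f^2)^{1/2}$ and $\alpha=1-\frac1n$.

\begin{lemma}\label{removable}
Let $F\ge0$ be locally bounded by a multiple of $W^\alpha$, and let $c\in\R$. If $\Delta F\ge cF$ holds very weakly in $\Omega\setminus\supp g$ and near each point of $\partial^*X$, then it holds very weakly in $X\setminus\supp g$.
\end{lemma}

\begin{proof}
Let $\Sigma\subset\partial X\setminus\partial^*X$ be the closed set of points that have no neighborhood in which the inequality holds. Suppose that $\Sigma\ne\emptyset$.

{\bf 1.} By Baire's theorem there is a nonempty relatively open subset of $\Sigma$ on which $\sigma(\bar B_r(x))\ge r^{n-1}/l$ for all $r<1/l$ and a fixed $l$. Since $\theta$ is lower semicontinuous, this subset contains a continuity point $x_0$ of $\theta|_\Sigma$.

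Let $x_j\in\Sigma$, $x_j\to x_0$ and $r_j\to0$. By volume comparison, every limit of $(X,d/r_j,x_j)$ is a cone of density $\theta(x_0)$, and all limits of points of $\Sigma$ are vertices. By Theorem \ref{bns}(c) this cone has boundary.

A cone with boundary and density $\frac12$ is a half-space, because its regular boundary points are vertices. As $x_0\notin\partial^*X$, we conclude that $\theta(x_0)<\frac12$. So the set of vertices is $\R^k$ with $k\le n-2$. If $k=n-2$, the cone is the product of $\R^{n-2}$ and a plane sector of angle $2\pi\theta(x_0)<\pi$.

{\bf 2.} Put $\Xi(x,r)=r^{n-2-\alpha}(\sup_{B_{4r}(x)}f)^\alpha$. We claim that there is a small $\tau>0$ with the following property. If $x\in\Sigma$ is close to $x_0$, $r$ is small and $\{y_i\}$ is a maximal $\tau r$-separated subset of $\Sigma\cap B_r(x)$, then
\begin{equation}\label{contract}
\sum_i\Xi(y_i,\tau r)\le\tfrac12\Xi(x,r).
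\end{equation}
It suffices to check this for large $j$ along convergent sequences as in Step 1. Then there are at most $C\tau^{-k}$ points $y_i$. If $k\le n-3$, the sum is at most $C\tau^{1-\alpha}\Xi(x,r)$.

If $k=n-2$, normalize $f$ so that its supremum on $B_{4r_j}(x_j)$ is $1$. A subsequence converges to a bounded harmonic function on the wedge. By the boundary H\"older estimate, the limit vanishes on the open faces. It therefore decays at the edge with exponent $a=1/(2\theta(x_0))>1$. The mean value inequality for the subharmonic function $f$ gives $\sup_{B_{4\tau r_j}(y_i)}f\le C\tau^a$ for large $j$. So the sum is at most $C\tau^{\alpha(a-1)}\Xi(x,r)$. In both cases $C$ depends only on $n$ and $\theta(x_0)$, and the claim follows.

{\bf 3.} Fix a small $r$. Iterating \eqref{contract}, we cover $\Sigma\cap B_r(x_0)$ by balls $B_s(y_i)$ with $s$ and $\sum\Xi(y_i,s)$ arbitrarily small. After passing to an $s$-separated subfamily, the balls $B_{2s}(y_i)$ still cover, and the balls $B_{3s}(y_i)$ have bounded overlap. Choose $\chi:X\to[0,1]$ with $\chi=0$ on $\bigcup B_{2s}(y_i)$, $\chi=1$ outside $\bigcup B_{3s}(y_i)$ and $s|\nabla\chi|+s^2|\Delta\chi|\le C$.

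Let $\phi\ge0$ be a test function supported in $B_r(x_0)$. The very weak inequality holds for $\chi\phi$. By Caccioppoli's inequality, replacing $\chi\phi$ by $\phi$ causes an error of at most
\[
Cs^{-2}\sum_i\int_{B_{3s}(y_i)}W^\alpha\le C\sum_i\Xi(y_i,s),
\]
with $C$ independent of $s$. Hence the inequality holds for $\phi$, contradicting $x_0\in\Sigma$.
\end{proof}

\begin{proposition}\label{conditional}
If \eqref{visible} holds, then $\Delta\rho\le-K\rho$ in $\Omega$.
\end{proposition}

\begin{proof}
A symmetric $n\times n$ matrix $B$ and a unit vector $\nu$ satisfy the refined Kato inequality $(1+\frac1n)|B\nu|^2\le|B|^2+C(\operatorname{tr}B)^2$. Moreover $\frac12\Delta f^2\ge w^2$ outside $\supp g$, and $|\nabla W|^2\le|\nabla w|^2+w^2$. So wherever \eqref{dirbochner} holds we have
\[
\tfrac12\Delta W^2\ge(1+\tfrac1n)|\nabla W|^2-C'W^2,\qquad C'=C'(n,\lambda).
\]
The chain rule for $(W^2+\delta)^{\alpha/2}$ and the limit $\delta\to0$ give $\Delta W^\alpha\ge-C'W^\alpha$ there. By Proposition \ref{regular} and Lemmas \ref{removable} and \ref{veryweak}, $W$ is locally bounded on $X$.

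In the same way, \eqref{bochner} and \eqref{dirbochner} give
\[
\Delta w\ge(K+\lambda)w-|\nabla g|
\]
in $\Omega$ and near $\partial^*X$. Since $w$ is now locally bounded by a multiple of $W^\alpha$, this holds very weakly on $X$ by Lemma \ref{removable}. Let $\psi\ge0$ be bounded with compact support. We test with $\chi\,(K+\lambda-\Delta)^{-1}\psi$ and let the cutoff function $\chi$ increase to $1$, with bounded gradient and Laplacian. As $w\in L^2$, we get $\int w\psi\le(K+\lambda)^{-1}\int\psi$. Thus $f$ is $(K+\lambda)^{-1}$-Lipschitz, and $f\le\rho/(K+\lambda)$.

Let $g$ increase to $\rho$. Then $\lambda f$ increases to a Lipschitz function $\rho_\lambda\le\frac\lambda{K+\lambda}\rho$ with
\[
\Delta\rho_\lambda=\lambda(\rho_\lambda-\rho)\le-\frac{\lambda K}{K+\lambda}\rho\quad\text{in }\Omega.
\]
For fixed $g$ we have $\lambda f\to g$ in $L^2$ as $\lambda\to\infty$. Hence $\rho_\lambda\to\rho$, with bounded Lipschitz constants, and the claim follows.
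\end{proof}

\subsection{Proof of Theorem \ref{boundary}(i) and (ii)}
It was observed in \cite[Section 7]{BNS} that a Laplacian bound for $\rho$ gives a lower bound for $\sigma$. We apply this idea to an extremal counterexample.

Let $\mathcal G$ be the class of noncollapsed cones without boundary which, pointed at a vertex, are limits of noncollapsed $RCD(-1/j,n)$ spaces $(X_j,p_j)$ with $p_j\in\partial X_j$. If some limit of boundary points is not a boundary point, then its tangent cones belong to $\mathcal G$, by Theorem \ref{bns}(c) and a diagonal argument.

Suppose that $\mathcal G\ne\emptyset$. The same argument shows that some element of $\mathcal G$ has maximal density $\theta^*$. Let $(X_j,p_j)$ converge to it. We may assume that $p_j\in\partial^*X_j$. For a small $a>0$ put
\[
r_j=\sup\{r\le1:\ \sigma(B_r(p_j))\ge ar^{n-1}\}>0 .
\]
By Theorem \ref{bns}(c), $r_j\to0$. A limit $(X',p')$ of $(X_j,d/r_j,p_j)$ is $RCD(0,n)$ and satisfies
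\[
\HH^n(B_R(x))\ge\theta^*\omega_nR^n\ \ \forall x,R,\qquad\sigma(\bar B_1(p'))\ge a,\qquad\sigma(B_R(p'))\le aR^{n-1}\ \ \forall R>1 .
\]

The space $X'$ satisfies \eqref{visible}. Otherwise some $x\in\partial X'$ has a tangent cone without boundary. This cone lies in $\mathcal G$, so $\theta(x)\le\theta^*$. Then $X'$ is a cone with vertex $x$ and coincides with that tangent cone, although it has boundary.

By Proposition \ref{conditional}, the needle densities of $\rho$ on $X'$ are nonincreasing. Let $\sigma'$ be a weak limit of $s^{-1}\HH^n|_{\{\rho<s\}}$ as $s\to0$. Theorem \ref{bns}(b) gives $\sigma'(B_r)\le Cr^{n-1}$, and hence $\sigma'\le C\sigma$, with $C=C(n,\theta^*)$. Let $x\in\partial X'\cap\bar B_1(p')$. The needles that meet $B_1(x)$ start in $B_2(x)$, so
\[
\theta^*\omega_n\le\HH^n(B_1(x))\le\sigma'(\bar B_3(x))\le C(n,\theta^*)\,a .
\]
This is false for small $a$. Hence $\mathcal G=\emptyset$, and limits of boundary points are boundary points. The lower bound in (ii) follows by scaling, compactness and Theorem \ref{bns}(a),(c). In particular \eqref{visible} always holds, and Proposition \ref{conditional} gives (i). \qed

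\begin{remark}
It follows that boundaries converge in the local Hausdorff sense under noncollapsed convergence. In particular, $x\in\partial X$ if and only if some, or equivalently every, tangent cone at $x$ has boundary. A cone has boundary if and only if its cross-section does. By induction on $n$, the set $\partial X$ is therefore the boundary in the sense of \cite{KM}.
\end{remark}

\section{A Reilly inequality}\label{sec:reilly}

In this section $X$ is a noncollapsed $RCD(K',n)$ space with boundary, $\Phi>0$ is locally Lipschitz, and $X$ with the measure $\m=\Phi\HH^n$ is $RCD(K,N)$. The Laplacian and the needle densities refer to $\m$. We put $\s=\Phi\sigma$ and $\nu=\nabla\rho$. Constants may depend on a compact set containing the relevant supports.

\subsection{Mean curvature}
By Theorem \ref{boundary}(i) we have $(\log h_\gamma)'\le C$ for $s\le1$, locally uniformly in $\gamma(0)$. Hence $h_\gamma(0)>0$, and $h'_\gamma$ has a finite limit $h_\gamma'(0)$ at $0$. We normalize the disintegration so that $h_\gamma(0)=1$. Let
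\[
k_\eps(s)=2\eps^{-2}(\eps-s)^+,
\]
and write $k_\eps$ also for $k_\eps\circ\rho$. By Theorem \ref{bns}(b), the measures $k_\eps\m$ locally satisfy the hypothesis of \eqref{trace}, uniformly in $\eps$.

\begin{lemma}\label{layer}
As $\eps\to0$, the measures $k_\eps\m$ converge weakly to $\s$, which is the image of $\mathfrak q$ under $\gamma\mapsto\gamma(0)$. If $v\in D(\Delta)$ is Lipschitz with bounded Laplacian, then $(v\circ\gamma)'(0)=0$ for $\mathfrak q$-a.e.\ $\gamma$, and $k_\eps\ip{\nabla v}\nu\to0$ in $L^2_{loc}(X)$.
\end{lemma}

\begin{proof}
For bounded $F$ with compact support,
\[
\int Fk_\eps\,d\m=\int_{\partial X}\int_{B_{2\eps}(p)}\frac{F(x)k_\eps(x)}{\sigma(B_{2\eps}(x))}\,d\m(x)\,d\sigma(p).
\]
By Theorem \ref{boundary}(ii) the inner integral is uniformly bounded. At $p\in\partial^*X$ its limit can be computed on $\R^n_+$, by Theorem \ref{bns}(c),(d). For continuous $F$ the limit is $F(p)\Phi(p)$. Thus $k_\eps\m\to\s$. Now disintegrate the left side. Fatou's lemma shows that the image of $\mathfrak q$ is locally finite, and dominated convergence identifies it with $\s$.

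Every blow-up of $v$ at $p\in\partial^*X$ is a Lipschitz harmonic function on $\R^n_+$ with Neumann condition. It is therefore linear and independent of $x_n$. The rescalings of $v$ and $\rho$ converge strongly in $W^{1,2}_{loc}$, the latter because $|\nabla\rho|=1$. So the above formula gives $k_\eps\ip{\nabla v}\nu\to0$ in $L^1_{loc}$. By \eqref{second}, $(v\circ\gamma)'$ has a limit at $0$, and by Fatou's lemma this limit vanishes for a.e.\ $\gamma$.

Finally, $|(v\circ\gamma)'(s)|^2\le s\int_0^s|\Hess v|^2$ and $h_\gamma(s)\le Ch_\gamma(t)$ for $t\le s\le1$. Hence locally $\int k_\eps^2\ip{\nabla v}\nu^2d\m\le C\int_{\{\rho<\eps\}}|\Hess v|^2d\m\to0$.
\end{proof}

We define $H:\partial X\to(-\infty,\infty]$ as the conditional expectation of $-h_\gamma'(0)$ given $\gamma(0)$. It is locally bounded from below, and $H\ge0$ if $\Phi=1$.

\subsection{The inhomogeneous Neumann problem}
Let $g\in L^2\cap L^\infty(\m)$, and let $q\in L^2(\s)$ have compact support. The \emph{solution with data $(g,q)$} is the function $f\in W^{1,2}(X)$ with
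\[
\int(\ip{\nabla f}{\nabla\psi}+f\psi)\,d\m=\int g\psi\,d\m+\int q\psi\,d\s\qquad\forall\psi\in W^{1,2}(X).
\]
For such $f$ the expressions $\Delta f=f-g$, $\Hess f$ and $\RR(f,\phi)$ are understood on $\Omega$.

\begin{lemma}\label{tracelemma}
Suppose that $\Hess f\in L^2(\Omega)$, and put $w=|\nabla f|$. Then $w\in W^{1,2}(X)$. If $\kappa$ is a Lipschitz function on $\partial X$ with compact support $L$, then
\begin{equation}\label{interp}
\|\kappa f\|_{\MM(L)}\le Ct^{1/2}\|\Hess f\|_2+C_t\|f\|_{W^{1,2}}\qquad\forall t\in(0,1].
\end{equation}
Moreover, the traces satisfy
\begin{equation}\label{pyth}
w^2=|\nb f|^2+q^2\qquad\s\text{-a.e.}
\end{equation}
\end{lemma}

\begin{proof}
The first claim follows from Subsection \ref{sec:traces}. Put $w^*=\sup_{r<1}w_r$. The Poincar\'e inequality gives $|f(x)-f(y)|\le Cd(x,y)(w^*(x)+w^*(y))$ for nearby points, and \eqref{trace} for $w$ yields \eqref{interp}.

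Almost every $p\in\partial^*X$ is an $L^2(\m)$-Lebesgue point of $w$ and $f$, an $L^2(\s)$-Lebesgue point of $q$, and a point of approximate differentiability of $f|_{\partial X}$. At such a point the functions $(f-f(p))/r$ subconverge to a harmonic function $f_\infty$ on the open half-space. The convergence is weak in $W^{1,2}_{loc}$ up to the boundary and strong in the interior. Thus $|\nabla f_\infty|\equiv w(p)$, and $f_\infty$ is affine.

Passing to the limit in the weak formulation shows that the outer normal derivative of $f_\infty$ is $q(p)$. Since traces converge, its tangential slope is $|\nb f|(p)$. This proves \eqref{pyth}.
\end{proof}

\begin{theorem}\label{reilly}
Let $f$ be the solution with data $(g,q)$, where $q\in\MM$. Then
\begin{equation}\label{H2}
\|\Hess f\|_2\le C(\|g\|_2+\|q\|_2+\|\nb q\|_2).
\end{equation}
If $\phi\ge0$ is Lipschitz with compact support, or if $\phi=1$, then
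\begin{equation}\label{reillyineq}
\RR(f,\phi)+\int\phi Hq^2\,d\s\le\int\ip{2\phi\nb q+q\nb\phi}{\nb f}\,d\s .
\end{equation}
\end{theorem}

\begin{proof}
Assume first that $q$ is a test function, and that $\phi$ is a test function or $\phi=1$.

{\bf 1.} Write $k=k_\eps$ and let $f_\eps=(1-\Delta)^{-1}(g+qk)$. This function is Lipschitz and has bounded Laplacian. By \eqref{trace} and Lemma \ref{layer}, $f_\eps\to f$ in $W^{1,2}$. The heat kernel bounds give, on compact sets,
\[
|\nabla f_\eps|(x)\le C+C\int d(x,y)^{1-n}|q|k\,d\m(y)\le C(1+|\log\rho(x)|).
\]
So $\nabla f_\eps$ is bounded in $L^6_{loc}$.

{\bf 2.} Define a function $S$ on each needle by
\[
S(s)h_\gamma(s)=-\int_s^{L_\gamma}k'(t)h_\gamma(t)\,dt .
\]
Then $0\le S\le(1+C\eps)k$. Put $\mathsf P(a,b)=k\ip ab-S\ip a\nu\ip b\nu$, and let $\chi$ be Lipschitz with compact support. We integrate by parts along the needles, using \eqref{second}. There are no boundary terms, because $(f_\eps\circ\gamma)'(0)=0$ and $Sh_\gamma$ vanishes at $L_\gamma$. Hence
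\[
\int\chi S\Hess f_\eps(\nu,\nu)\,d\m=-\int\big(S\ip{\nabla\chi}\nu+\chi k'\big)\ip{\nabla f_\eps}\nu\,d\m .
\]
Subtracting $\int\chi k\Delta f_\eps\,d\m=-\int\ip{\nabla(\chi k)}{\nabla f_\eps}d\m$, we get
\begin{equation}\label{divP}
\int\chi\big(S\Hess f_\eps(\nu,\nu)-k\Delta f_\eps\big)d\m=\int\mathsf P(\nabla\chi,\nabla f_\eps)\,d\m .
\end{equation}

Let $\mathsf B_\eps=\Hess f_\eps+qS\,\nu\otimes\nu$. Let $\RR_\eps$ be the expression $\RR(f_\eps,\phi)$ with $\Hess f_\eps$ replaced by $\mathsf B_\eps$, and with $\Delta f_\eps$ replaced by $\Delta f_\eps+qk=f_\eps-g$. Expand the squares, and use $\RR(f_\eps,\phi)\le0$ and \eqref{divP} with $\chi=\phi q$. The result is
\begin{equation}\label{approx}
\RR_\eps\le\int\mathsf P(2\phi\nabla q+q\nabla\phi,\nabla f_\eps)\,d\m+\int\phi q^2(S^2-k^2)\,d\m .
\end{equation}

{\bf 3.} We have $\int(S^2-k^2)^+h_\gamma\,ds\le C$. If $\eps<L_\gamma$, then $(S-k)h_\gamma=\int_s^\eps kh_\gamma'$. Since $2\int_0^\eps k(s)\int_s^\eps k=1$, the measures $(S^2-k^2)h_\gamma\,ds$ converge to $h_\gamma'(0)\delta_0$. By Fatou's lemma, the upper limit of the last term in \eqref{approx} is at most $-\int\phi Hq^2d\s$.

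{\bf 4.} Let $\chi$ be a test function and put $F^\eps=\ip{\nabla\chi}{\nabla f_\eps}$. By Lemma \ref{layer}, $S\ip{\nabla\chi}\nu\to0$ in $L^2$. Hence $\mathsf P(\nabla\chi,\nabla f_\eps)-kF^\eps\to0$ in $L^1$. Furthermore,
\[
\nabla F^\eps=\Hess\chi\,\nabla f_\eps+\mathsf B_\eps\nabla\chi-qS\ip{\nabla\chi}\nu\nu ,
\]
so that $\|\nabla F^\eps\|_{3/2}\le C(1+\|\mathsf B_\eps\|_2)$. Now \eqref{trace} and \eqref{approx} with $\phi=1$ give $\|\mathsf B_\eps\|_2^2\le C(1+\|\mathsf B_\eps\|_2)$. So $\mathsf B_\eps$ is bounded in $L^2$.

Since $\mathsf B_\eps=\Hess f_\eps$ on $\{\rho>\eps\}$, the weak limit of $\mathsf B_\eps$ is $\Hess f$. Therefore $\Hess f\in L^2$ and $\RR(f,\phi)\le\liminf\RR_\eps$. By \eqref{trace} with $p=\frac32$, the measures $kF^\eps\m$ converge weakly to the trace of $\ip{\nabla\chi}{\nabla f}$ times $\s$. This trace equals $\ip{\nb\chi}{\nb f}$, by \eqref{pyth} for $f\pm\chi$. Taking $\chi=q$ and $\chi=\phi$, we obtain \eqref{reillyineq}.

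{\bf 5.} Estimate \eqref{H2} follows from \eqref{reillyineq} with $\phi=1$, the local lower bound for $H$, and \eqref{interp}. For general $q$ and $\phi$ we use the approximation by test functions from Subsection \ref{sec:traces}. By \eqref{H2} and \eqref{interp}, the Hessians and the tangential gradients of the corresponding solutions converge. The term containing $H$ is lower semicontinuous by Fatou's lemma.
\end{proof}

\section{Bochner's inequality on glued spaces}

We call $\I:Y_0\to Y_1$ \emph{admissible} if it is a locally bi-Lipschitz homeomorphism for the restricted metrics and its differential is an isometry a.e. An admissible map preserves $\HH^{n-1}$, the class $\MM$ and the products $\ip{\nb\cdot}{\nb\cdot}$. We identify $Y_0$ and $Y_1$ and denote this set by $Y$.

\begin{proposition}\label{gluing}
Let $X_i$, $Y_i$ and $\Phi_i$ be as in Theorem \ref{weighted}, but let $\I$ be any admissible map. If $Z$ is complete and \eqref{H} holds, then $(Z,d_Z,\m)$ with $\m=\m_0+\m_1$ is $RCD(K,N)$.
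\end{proposition}

\begin{proof}
{\bf 1.} The inclusions $X_i\to Z$ are locally bi-Lipschitz, and they are local isometries outside the null set $Y$. Thus $Z$ is a complete, locally compact length space, and hence proper.

We claim that $W^{1,2}(Z)$ consists of the pairs $(f_0,f_1)\in W^{1,2}(X_0)\times W^{1,2}(X_1)$ with equal traces on $Y$, and that the Cheeger energy is the sum of the two energies. These pairs form a closed subspace that contains the compactly supported Lipschitz functions. Conversely, by \eqref{trace} such a pair satisfies the $L^2$-Poincar\'e inequality on small balls of $Z$, locally uniformly. If it has compact support, its averages are therefore Lipschitz functions of bounded energy, and Mazur's lemma applies. The general case follows by cutting off.

So $Z$ is infinitesimally Hilbertian. A Sobolev function with $|\nabla f|\le1$ is $1$-Lipschitz on each $X_i$, and therefore on $Z$.

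{\bf 2.} Let $g\in L^2\cap L^\infty(Z)$, and let $\kappa\ge0$ be Lipschitz on $Y$ with compact support $L$. Let $(f_0,f_1)$ minimize
\[
\sum_{i=0,1}\int_{X_i}(|\nabla f_i|^2+f_i^2-2gf_i)\,d\m+\int_Y\kappa(f_0-f_1)^2d\s
\]
among all pairs. Equivalently, $f_0$ and $f_1$ are the solutions with data $(g,q)$ and $(g,-q)$, where $q=\kappa(f_1-f_0)$.

We claim that $q\in\MM(L)$. For $\tilde q\in L^2(L)$ let $T\tilde q=\kappa(\tilde f_0+\tilde f_1)$, where $\tilde f_i$ is the solution on $X_i$ with data $(0,\tilde q)$. Then $q+Tq$ is $\kappa$ times the difference of the solutions with data $(g,0)$, so it lies in $\MM(L)$. The operator $I+T$ is injective on $L^2(L)$, by uniqueness of the minimizer. The maps $\tilde q\mapsto\tilde f_i\in W^{1,2}$ are compact, being adjoint to the traces. By \eqref{H2} and \eqref{interp}, $T$ is therefore a compact operator on $\MM(L)$. The Fredholm alternative proves the claim.

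{\bf 3.} Take an increasing sequence $\kappa_j$ such that, on every compact set, $\kappa_j=j$ for large $j$. Let $f_i^j$ and $q_j$ be the corresponding functions. By monotone convergence of quadratic forms, $(f_0^j,f_1^j)$ converges in $W^{1,2}\times W^{1,2}$ to $f=(1-\Delta_Z)^{-1}g$, and $\int\kappa_j(f_0^j-f_1^j)^2d\s\to0$.

Let $\psi$ be Lipschitz on $Z$ with compact support. We add the inequalities \eqref{reillyineq} on $X_0$ and $X_1$, with $\phi=\psi^2$. For large $j$ we have $f^j_0-f^j_1=-q_j/j$ near $\supp\psi$, so the right sides add up to
\[
-\frac2j\int\big(\psi^2|\nb q_j|^2+\psi q_j\ip{\nb\psi}{\nb q_j}\big)d\s .
\]
The mean curvature terms have a nonnegative sum by \eqref{H}. Hence
\begin{equation}\label{key}
\sum_{i=0,1}\RR(f_i^j,\psi^2)+j\int\psi^2|\nb f^j_0-\nb f_1^j|^2d\s\le j\int(f^j_0-f^j_1)^2|\nb\psi|^2d\s\longrightarrow0 .
\end{equation}

It follows that the Hessians are locally bounded in $L^2$, and that $\RR(f,\psi^2)\le0$. It also follows that $\nb f_0^j-\nb f_1^j\to0$ in $L^2_{loc}(Y)$. By \eqref{pyth}, the traces of $|\nabla f_0^j|$ and $|\nabla f_1^j|$ differ by at most $|\nb f_0^j-\nb f_1^j|$. So the two traces of $w=|\nabla f|$ agree.

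Since $Z$ is proper, we can let $\psi\uparrow1$ with $\|\nabla\psi\|_\infty\to0$. This gives $\|\Hess f\|_2^2\le\|\Delta f\|_2^2-K\|\nabla f\|_2^2$. By density we conclude that every $f\in D(\Delta_Z)$ satisfies $|\nabla f|\in W^{1,2}(Z)$, and $\RR(f,\phi)\le0$ for all bounded Lipschitz $\phi\ge0$. In particular \eqref{bochner} holds on $Z$.

{\bf 4.} For $F\in W^{1,2}(Z)$, $\lambda>|K|$ and $f=(\lambda-\Delta)^{-1}F$, inequality \eqref{bochner} yields $(K+\lambda-\Delta)|\nabla f|\le|\nabla F|$. Iterating the resolvent, we get $|\nabla P_tF|\le e^{-Kt}P_t|\nabla F|$. The usual interpolation \cite[Section 5.5]{BGL} then gives, for integrable $0\le F\le1$ and $t\le1$,
\[
-P_tF\log P_tF\ge\int_0^tP_s\Big(\frac{|\nabla P_{t-s}F|^2}{P_{t-s}F}\Big)ds\ge ct\,\frac{|\nabla P_tF|^2}{P_tF}.
\]
So $\sqrt{-\log P_1F}$ is Lipschitz if $F\ne0$. As $P_1F$ is integrable, $\int e^{-Cd(o,\cdot)^2}d\m<\infty$ for some $C$. The estimate also gives $|\nabla P_tF|\le Ct^{-1/2}$. Hence bounded functions in $D(\Delta)$ with bounded Laplacian are Lipschitz.

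{\bf 5.} Let $f\in D(\Delta)$ with $\Delta f\in W^{1,2}$. By Step 3,
\[
\tfrac12\Delta|\nabla f|^2-\ip{\nabla f}{\nabla\Delta f}-K|\nabla f|^2
\]
is a nonnegative Radon measure. On $Z\setminus Y$ it dominates $\frac1N(\Delta f)^2\m$, because the pieces are $RCD(K,N)$. Since $\m(Y)=0$, it does so on $Z$. By Steps 1 and 4, Theorem \ref{BE} applies.
\end{proof}

The identity is admissible. So Proposition \ref{gluing} already proves Corollary \ref{double}, also for doubles along an open and closed part of the boundary.

\section{Proof of Theorems \ref{main} and \ref{weighted}}

It remains to show that intrinsic isometries are admissible.

\begin{proof}[Proof of Theorem \ref{boundary}(iii)]
We work near a fixed compact subset of $\partial X$, at small scales, and with $\Phi=1$.

{\bf 1.} As in \cite{KoM}, the Reilly inequality gives information on the boundary itself. Let $q$ be Lipschitz on $\partial X$, and suppose that $E=\{q\ne0\}$ has small measure $a$. We claim the Faber--Krahn inequality
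\begin{equation}\label{FK}
\|q\|_2\le Ca^{\frac1{n-1}}\|\nb q\|_2 .
\end{equation}
Let $f$ be the solution with data $(0,q)$, let $w=|\nabla f|$ and put $\Lambda=\|w\|_{L^2(E,\sigma)}$. By \eqref{pyth}, $\|q\|_2\le\Lambda$. Since $\nb q=0$ a.e.\ outside $E$, inequality \eqref{reillyineq} gives
\[
\|\Hess f\|_2^2\le C\Lambda^2+2\Lambda\|\nb q\|_2 .
\]
The heat kernel bounds give $w_t\le Ct^{1-n}\|q\|_1$. So by \eqref{trace}
\[
\Lambda\le Ct^{1/2}\|\Hess f\|_2+Ct^{1-n}a\Lambda .
\]
Choose $t$ with $Ct^{1-n}a=\frac12$. Then $\Lambda^2\le Ct(\Lambda^2+\Lambda\|\nb q\|_2)$, and \eqref{FK} follows because $t$ is small.

{\bf 2.} Let $d_j$ be the length metric on $X$ in which the part of a curve that lies in $\Omega$ is counted $j$ times. Then $d\le d_j\le jd$, and $d_j\uparrow d_{\partial X}$ on $\partial X$ by the Arzel\`a--Ascoli theorem.

Call a Lipschitz map from a compact subset of $\R$ to $\partial X$ a \emph{fragment}. Filling the gaps of a fragment with geodesics, we see that its metric speeds for $d_j$ and $d$ agree at almost every density point of its domain. By rectifiability, $|\nb d_j(x,\cdot)|\le1$ a.e.

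We now use Carron's iteration \cite{Car}. For $x\in\partial X$ put $v(r)=r^{1-n}\sigma(\{d_j(x,\cdot)<r\})$. Inequality \eqref{FK} for $q=(r-d_j(x,\cdot))^+$ gives
\[
v(r/2)\le Cv(r)^{1+\frac2{n-1}},
\]
with $C$ independent of $j$. If $v(r)$ were below a constant depending only on $C$ and $n$, then $v(2^{-l}r)\to0$ as $l\to\infty$. This would contradict Theorem \ref{boundary}(ii), since $d_j\le jd$. Letting $j\to\infty$ we get
\[
\sigma(\{d_{\partial X}(x,\cdot)\le r\})\ge cr^{n-1}.
\]
Together with Theorem \ref{bns}(b), this shows that $\partial X\cap B_r(x)$ is covered by a bounded number of $d_{\partial X}$-balls of radius $r$. In particular, compact subsets of $\partial X$ are totally bounded for $d_{\partial X}$. They are also complete, as $d_{\partial X}$ is lower semicontinuous. Hence $d_{\partial X}$ and $d$ induce the same topology.

{\bf 3.} A noncollapsed $RCD(0,n)$ space with Euclidean volume growth has connected boundary. Indeed, suppose that the boundary is the disjoint union of nonempty closed sets $A$ and $B$. By Proposition \ref{gluing}, the double along $A$ is $RCD(0,n)$, and its asymptotic volume ratio is twice as large. Its boundary is again disconnected, since each copy of $B$ is open and closed in it. Repeating this contradicts Bishop's inequality.

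Boundaries converge under blow-up. So a compactness argument gives a constant $C$ such that any nearby points $x,y\in\partial X$, at distance $r$, are joined by a finite chain in $\partial X\cap B_{Cr}(x)$ with steps of size at most $r/2$. By iteration there are chains in $\partial X\cap B_{2Cr}(x)$ with arbitrarily small steps. By Step 2 we may assume that these steps have $d_{\partial X}$-size at most $r$. Such a chain is covered by a bounded number of $d_{\partial X}$-balls of radius $r$. Therefore $d_{\partial X}(x,y)\le C'r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{weighted}]
By Theorem \ref{boundary}(iii), $\I$ is a locally bi-Lipschitz homeomorphism for the restricted metrics. Moreover, the small gaps of a fragment can now be filled by curves in the boundary of comparable length. So the speeds of a fragment for $d$ and $d_{\partial X}$ agree a.e. Hence $\I$ preserves the speed of fragments, and its differential is an isometry a.e. Thus $\I$ is admissible, and Proposition \ref{gluing} shows that the conditions are sufficient.

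Conversely, let $Z$ be $RCD(K,N)$. Then $Z$ is complete. By Lemma \ref{layer}, almost every $p\in Y$ is the starting point of needles $\gamma_0$ in $X_0$ and $\gamma_1$ in $X_1$. Their concatenation lies in a needle of the signed distance from $Y$. Since $Z$ is non-branching, $\gamma_0$ and $\gamma_1$ are determined by $p$.

On both sides the starting points are distributed according to $\s$. By uniqueness of the disintegration, the density of the needle through $p$ is therefore, near $p$ and up to a constant factor, equal to $h_{\gamma_0}(-s)$ for $s<0$ and to $h_{\gamma_1}(s)$ for $s>0$. Its logarithm is semiconcave. Hence $h_{\gamma_1}'(0)\le-h_{\gamma_0}'(0)$, which is \eqref{H}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $\Phi_i=1$. Then $H_i\ge0$ by Theorem \ref{boundary}(i). Moreover $\m_0+\m_1=\HH^n_Z$, because $Y$ is $\HH^n_Z$-null and the inclusions are local isometries outside $Y$. Now apply Theorem \ref{weighted}.
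\end{proof}

\begin{example}\label{ex1}
Let $X_0$ and $X_1$ be closed ideal triangles in the hyperbolic plane. Their boundaries consist of three lines. Identify two pairs of sides as in the double, and the third pair after a nonzero translation. This is an isometry of the induced length metrics, but the glued surface is incomplete \cite[Section 3.4]{Thu}.
\end{example}

\begin{example}\label{ex2}
The half-space $\R^n_+$ with the weight $\Phi=x_n^2$ is $RCD(0,n+2)$. The weight is semiconcave, and its normal derivative vanishes on the boundary. The double is $(\R^n,x_n^2\,dx)$. It satisfies no condition $CD(K,N)$, because a $CD(K,N)$ density cannot vanish in the interior of a needle. So a positivity assumption along the glued set is needed, both here and in \cite[Theorem 1.1]{KKS}.
\end{example}

\begin{thebibliography}{CFMS81}

\bibitem[AGS15]{AGS} L. Ambrosio, N. Gigli, G. Savar\'e, \emph{Bakry--\'Emery curvature-dimension condition and Riemannian Ricci curvature bounds}, Ann. Probab. 43 (2015).

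\bibitem[AH18]{AH} L. Ambrosio, S. Honda, \emph{Local spectral convergence in $RCD^*(K,N)$ spaces}, Nonlinear Anal. 177 (2018).

\bibitem[AMS19]{AMS} L. Ambrosio, A. Mondino, G. Savar\'e, \emph{Nonlinear diffusion equations and curvature conditions in metric measure spaces}, Mem. Amer. Math. Soc. 262 (2019).

\bibitem[AS26]{AS} G. Antonelli, G. Sz\'ekelyhidi, \emph{Removability of non-isolated singularities for Einstein metrics and RCD spaces}, arXiv:2609.01464.

\bibitem[BGL14]{BGL} D. Bakry, I. Gentil, M. Ledoux, \emph{Analysis and geometry of Markov diffusion operators}, Springer, 2014.

\bibitem[BMS01]{BMS} J. Bj\"orn, P. MacManus, N. Shanmugalingam, \emph{Fat sets and pointwise boundary estimates for $p$-harmonic functions in metric spaces}, J. Anal. Math. 85 (2001).

\bibitem[BNS22]{BNS} E. Bru\`e, A. Naber, D. Semola, \emph{Boundary regularity and stability for spaces with Ricci bounded below}, Invent. Math. 228 (2022).

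\bibitem[CFMS81]{CFMS} L. Caffarelli, E. Fabes, S. Mortola, S. Salsa, \emph{Boundary behavior of nonnegative solutions of elliptic operators in divergence form}, Indiana Univ. Math. J. 30 (1981).

\bibitem[Car96]{Car} G. Carron, \emph{In\'egalit\'es isop\'erim\'etriques de Faber--Krahn et cons\'equences}, S\'emin. Congr. 1, Soc. Math. France, 1996.

\bibitem[CM21]{CMi} F. Cavalletti, E. Milman, \emph{The globalization theorem for the curvature-dimension condition}, Invent. Math. 226 (2021).

\bibitem[CM20]{CM} F. Cavalletti, A. Mondino, \emph{New formulas for the Laplacian of distance functions and applications}, Anal. PDE 13 (2020).

\bibitem[CJN21]{CJN} J. Cheeger, W. Jiang, A. Naber, \emph{Rectifiability of singular sets of noncollapsed limit spaces with Ricci curvature bounded below}, Ann. of Math. 193 (2021).

\bibitem[Den25]{Deng} Q. Deng, \emph{H\"older continuity of tangent cones in $RCD(K,N)$ spaces and applications to nonbranching}, Geom. Topol. 29 (2025).

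\bibitem[DPG16]{DPG16} G. De Philippis, N. Gigli, \emph{From volume cone to metric cone in the nonsmooth setting}, Geom. Funct. Anal. 26 (2016).

\bibitem[DPG18]{DPG18} G. De Philippis, N. Gigli, \emph{Non-collapsed spaces with Ricci curvature bounded from below}, J. \'Ec. polytech. Math. 5 (2018).

\bibitem[EKS15]{EKS} M. Erbar, K. Kuwada, K.-T. Sturm, \emph{On the equivalence of the entropic curvature-dimension condition and Bochner's inequality on metric measure spaces}, Invent. Math. 201 (2015).

\bibitem[Gig18]{Gig} N. Gigli, \emph{Nonsmooth differential geometry}, Mem. Amer. Math. Soc. 251 (2018).

\bibitem[GT21]{GT} N. Gigli, L. Tamanini, \emph{Second order differentiation formula on $RCD^*(K,N)$ spaces}, J. Eur. Math. Soc. 23 (2021).

\bibitem[GV21]{GV} N. Gigli, I. Y. Violo, \emph{Monotonicity formulas for harmonic functions in $RCD(0,N)$ spaces}, arXiv:2101.03331.

\bibitem[Gri85]{Gri} P. Grisvard, \emph{Elliptic problems in nonsmooth domains}, Pitman, 1985.

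\bibitem[Haj96]{Haj} P. Haj\l asz, \emph{Sobolev spaces on an arbitrary metric space}, Potential Anal. 5 (1996).

\bibitem[Han18]{Han} B.-X. Han, \emph{Ricci tensor on $RCD^*(K,N)$ spaces}, J. Geom. Anal. 28 (2018).

\bibitem[HS25]{HS} S. Honda, S. Sun, \emph{From almost smooth spaces to RCD spaces}, arXiv:2502.20998.

\bibitem[Jia14]{Jiang} R. Jiang, \emph{Cheeger-harmonic functions in metric measure spaces revisited}, J. Funct. Anal. 266 (2014).

\bibitem[JLZ16]{JLZ} R. Jiang, H. Li, H. Zhang, \emph{Heat kernel bounds on metric measure spaces and some applications}, Potential Anal. 44 (2016).

\bibitem[KKS20]{KKS} V. Kapovitch, C. Ketterer, K.-T. Sturm, \emph{On gluing Alexandrov spaces with lower Ricci curvature bounds}, arXiv:2003.06242.

\bibitem[KM21]{KM} V. Kapovitch, A. Mondino, \emph{On the topology and the boundary of $N$-dimensional $RCD(K,N)$ spaces}, Geom. Topol. 25 (2021).

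\bibitem[Ket20]{Ket20} C. Ketterer, \emph{The Heintze--Karcher inequality for metric measure spaces}, Proc. Amer. Math. Soc. 148 (2020).

\bibitem[Ket23]{Ket23} C. Ketterer, \emph{Glued spaces and lower Ricci curvature bounds}, arXiv:2308.06848.

\bibitem[Ket24]{Ket24} C. Ketterer, \emph{Glued spaces and lower curvature bounds}, arXiv:2408.13137.

\bibitem[KM17]{KoM} A. V. Kolesnikov, E. Milman, \emph{Poincar\'e and Brunn--Minkowski inequalities on the boundary of weighted Riemannian manifolds}, arXiv:1711.08825.

\bibitem[Li24]{Li} Z. Li, \emph{The globalization theorem for $CD(K,N)$ on locally finite spaces}, Ann. Mat. Pura Appl. 203 (2024).

\bibitem[MN19]{MN} A. Mondino, A. Naber, \emph{Structure theory of metric measure spaces with lower Ricci curvature bounds}, J. Eur. Math. Soc. 21 (2019).

\bibitem[PPV26]{PPV} E. Pasqualetto, Y. Peng, I. Y. Violo, \emph{Equivalent conditions for the double of a non-collapsed RCD space along its boundary}, arXiv:2612.11077.

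\bibitem[Per91]{Per} G. Perelman, \emph{Alexandrov's spaces with curvatures bounded from below II}, preprint, 1991.

\bibitem[Pet97]{Pet} A. Petrunin, \emph{Applications of quasigeodesics and gradient curves}, Comparison geometry, MSRI Publ. 30, 1997.

\bibitem[PS20]{PS} A. Profeta, K.-T. Sturm, \emph{Heat flow with Dirichlet boundary conditions via optimal transport and gluing of metric measure spaces}, Calc. Var. Partial Differential Equations 59 (2020).

\bibitem[Rei77]{Rei} R. C. Reilly, \emph{Applications of the Hessian operator in a Riemannian manifold}, Indiana Univ. Math. J. 26 (1977).

\bibitem[Thu97]{Thu} W. P. Thurston, \emph{Three-dimensional geometry and topology, Vol. 1}, Princeton University Press, 1997.

\end{thebibliography}

\end{document}
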